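\documentclass[11pt]{amsart}
\title[The Character of the Minimal Representation]{A Character Formula for the Minimal Representations of Split $p$-adic Groups of Types $D$ and $E$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Av}{Av}

\begin{document}

\begin{abstract}
Let $F$ be a finite extension of $\mathbb{Q}_p$ and let $G$ be a split simply connected group of type $D_n$, $E_6$, $E_7$ or $E_8$. We show that the character of the minimal representation of $G(F)$ is stable and we compute it at every regular semisimple element, with no restriction on $p$. Its value at $g$ is an exponential integral attached to a surface $x_1x_2x_3+A_1(x_1)+A_2(x_2)+A_3(x_3)=0$ depending on $g$, which in type $E$ is an affine del Pezzo surface. For compact $g$ the value is a finite sum involving only the numbers of points of this surface modulo powers of the maximal ideal.
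\end{abstract}

\maketitle

\section*{Introduction}

Let $G$ be a split simply connected group of type $D_n$ ($n\ge4$), $E_6$, $E_7$ or $E_8$ over a $p$-adic field $F$. The group $G(F)$ has a distinguished unitary representation $\Pi$, the minimal representation, constructed in \cite{Kaz} and \cite{KS}. It takes the place of the Weil representation in the theory of exceptional theta correspondences. We consider the problem of computing its Harish-Chandra character $\Theta$.

For the Weil representation the corresponding problem has a well-known answer in terms of a determinant and a Weil index; see \cite{How73} and \cite{Tho}. For $\Pi$ the difficulty is already present near the identity. There, at least for odd $p$, the function $\Theta$ is a linear combination of a constant and the Fourier transform $\widehat{\mu}_{\min}$ of the minimal nilpotent orbital integral \cite{GS}. The Fourier transforms attached to Richardson orbits can be obtained by parabolic induction, as in \cite{How74}, but the minimal orbit is rigid in types $D$ and $E$. We refer to \cite{DS} for the general problem of evaluating these functions.

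Several indirect descriptions of $\Theta$ are available. The restriction of $\Pi$ to a hyperspecial subgroup is decomposed in \cite{Sav96}, and \cite{SS} expresses the elliptic values of $\Theta$ as alternating sums over fixed facets in the building. In type $D$ the representation is a theta lift from $\mathrm{SL}_2$, and characters of lifts in the stable range are studied in \cite{LP}. In type $E$ we know of no earlier formula for $\Theta$, or for $\widehat{\mu}_{\min}$, on the whole regular set. We give one here which is the same in all types.

The Dynkin diagram of $G$ has three arms. Counting the branch node in each, their lengths $(\ell_1,\ell_2,\ell_3)$ are $(2,2,n-2)$, $(2,3,3)$, $(2,3,4)$ or $(2,3,5)$. For $\varepsilon\in\{\pm1\}^3$ let $\cB_\varepsilon$ be the affine space of polynomials
\begin{equation}\label{tripoly}
f=x_1x_2x_3+s_0+\sum_{j=1}^3A_j(x_j),\qquad A_j(x)=\varepsilon_jx^{\ell_j}+\sum_{i=1}^{\ell_j-1}s_{j,i}x^i.
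\end{equation}
Its dimension is the rank of $G$. In type $E_n$ the surface $f=0$ is the complement of a nodal anticanonical curve in a possibly singular del Pezzo surface of degree $9-n$.

Let $\fA$ be the Steinberg-Hitchin base of $G$ and $D_G$ the Weyl discriminant. An \emph{admissible parametrization} is an $F$-isomorphism $\fA\to\cB_\varepsilon$, for some $\varepsilon$, which carries the locus $D_G=0$ onto the locus of singular surfaces. We write $f_g$ for the polynomial which it attaches to $g\in G$. We will see in Proposition \ref{unique} that an admissible parametrization is unique up to diagram automorphisms and rescaling by roots of unity. For example, suppose that $g\in\mathrm{Spin}_{2n}$ has eigenvalues $t_i^{\pm1}$ in the standard representation and half-spin traces $\chi_\pm$. Then we may take
\begin{equation}\label{Dn}
f_g=x_1x_2x_3+x_1^2+x_2^2-\chi_+x_1-\chi_-x_2+C(x_3),
\end{equation}
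where $C(z)$ is the quotient in the Euclidean division of $\prod_i(t_i+t_i^{-1}-z)$ by $z^2-4$.

Let $\OO$ be the ring of integers of $F$, $\pp$ its maximal ideal and $q=|\OO/\pp|$. Let $\psi$ be a character of $F$ which is trivial on $\OO$ and not on $\pp^{-1}$, and give $\OO$ volume $1$. For $k\in\ZZ$ and $f\in\cB_\varepsilon(F)$ we put
$$I_k(f)=\int_\Omega\int_{|a|=q^k}\psi(af(x))\,da\,dx,$$
where $\Omega\subset F^3$ is any sufficiently large lattice; see Lemma \ref{lattice}. The general formula is as follows.

\begin{thm}\label{MAIN}
Admissible parametrizations exist. For any of them, any $p$, and any regular semisimple $g\in G(F)$ we have
$$\Theta(g)=\int_F|a|\int_{F^3}\psi(af_g(x))\,dx\,da:=\sum_{k\in\ZZ}q^kI_k(f_g).$$
The terms vanish for large $k$ and the series converges as $k\to-\infty$. In particular $\Theta$ is stable.
\end{thm}

On compact elements the integral can be replaced by a count of points.

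\begin{thm}\label{MAINCOMPACT}
Let $g\in G(F)$ be regular semisimple and contained in a compact subgroup. Then $f_g$ has coefficients in $\OO$. If $N_k$ is the number of zeros of $f_g$ in $(\OO/\pp^k)^3$, with $N_0=1$, then
$$\Theta(g)=1-q^{-1}+\sum_{k\ge1}q^{-k}\left(N_k-q^2N_{k-1}\right),$$
and the sum is finite.
\end{thm}

The centralizer of $g$ may be wildly ramified in both theorems. For odd $p$ they also determine $\widehat\mu_{\min}$: by homogeneity, for small regular $Y$ the value $\widehat\mu_{\min}(Y)$ is a fixed nonzero multiple of $\Theta(\exp p^2Y)-\Theta(\exp Y)$. We do not tabulate the coefficients of $f_g$ in type $E$. They are integer polynomials in the fundamental characters, and \S\ref{reduction} produces them by a finite sequence of substitutions.

The relation between the surfaces (\ref{tripoly}) and Weyl group quotients of tori is classical; see \cite{Loo}, \cite{DZ} and \cite{IST}, and \cite{KuS} for explicit families in a different normal form. Our contribution is that they compute a character. Two earlier appearances of surfaces are close to ours. Knop \cite{Kno} found the simple singularities in hyperplane sections of the projectivized minimal orbit, and Hales \cite{Hal} expressed subregular Shalika germs as integrals over surfaces. In rank one, the Gelfand-Graev formula \cite{GGPS} similarly describes characters of $\mathrm{SL}_2(F)$ by Fourier analysis in the trace.

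We prove Theorem \ref{MAIN} by taking the Fourier transform of $\Theta$ along one coordinate of $\fA$, one shell $|a|=q^k$ at a time. On a suitable Steinberg section this coordinate is the center of a Heisenberg group, and each shell contributes the trace of a finite rank operator in the model of \cite{KS}.

Section \ref{notation} fixes notation and lists the properties of $\Pi$ which we quote.

Section \ref{models} describes the Steinberg section and the action of a Coxeter element on $\Pi$.

Section \ref{analysis} contains three analytic preliminaries: the stability of $\Theta$, its decay along the distinguished coordinate, and the existence of $I_k(f)$.

Section \ref{general} proves Theorem \ref{MAIN}. The trace is first written as an exponential integral in many variables, all but three of which are then removed by Fourier inversion.

Section \ref{compact} deduces Theorem \ref{MAINCOMPACT}.

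\section{Notation, Conventions and Quoted Results}\label{notation}

Let $T\subset B=TU$ be a split maximal torus and a Borel subgroup of $G$. We write $\Phi$, $W$, $r$, $h$ and $Z$ for the root system, Weyl group, rank, Coxeter number and center, and $\rho$ for the half sum of the positive roots. Roots satisfy $(\gamma,\gamma)=2$ and are identified with coroots.

The simple roots $\alpha_v$ are $\alpha_0$, at the branch node, and $\alpha_{j,i}$ for $1\le i<\ell_j$, numbered outwards along the $j$th arm. The fundamental weights are $\omega_v$. With $\omega_{j,0}=\omega_0$ and $\omega_{j,\ell_j}=0$ we have
\begin{equation}\label{cartan}
\alpha_{j,i}=2\omega_{j,i}-\omega_{j,i-1}-\omega_{j,i+1}.
\end{equation}
The tables of \cite{Bou} show that each $\omega_v$ is a positive combination of all the simple roots, and that each $\omega_0-\omega_v$ is a nonnegative combination. We will often use that $\sum_j1/\ell_j>1$.

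Fix a Chevalley basis $e_\gamma$, with root subgroups $u_\gamma(t)$ and the usual representatives $n_\gamma$ of the reflections $\sigma_\gamma$. The $n_\gamma$ generate the Tits group, which permutes the vectors $\pm e_\gamma$. The symbol $\pm$ always denotes a sign determined by these choices. The fundamental characters $\chi_v$ give the map $\chi:G\to\fA=\mathbb{A}^r$, whose fibers in the regular semisimple set of $G(F)$ are the stable classes. The hypersurface $D_G=0$ in $\fA$ is irreducible, since it is the image of the connected group $\ker\alpha_0\subset T$.

We use the following known facts.

\begin{prop}\label{known}
\begin{itemize}
\item[a)] $\Pi$ is the irreducible spherical representation attached to the unramified character $|\rho-\omega_0|$ of $T(F)$. It is unitary.
\item[b)] The Iwahori-fixed vectors of $\Pi$ have a basis $\phi_v$ indexed by the $r+1$ nodes of the affine diagram. The standard Hecke operators satisfy $T_v\phi_v=-\phi_v$. For $u\ne v$ we have $T_v\phi_u=q\phi_u+q^{1/2}\phi_v$ if $u$ and $v$ are adjacent, and $T_v\phi_u=q\phi_u$ otherwise.
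\item[c)] The Aubert dual $\delta$ of $\Pi$ is square integrable. It is the only tempered subquotient, up to isomorphism, of the principal series containing $\Pi$.
\end{itemize}
\end{prop}
\begin{proof}
For a) and b) see \cite{KS}, \cite{Sav94} and \cite{GS}. Square integrability is due to Lusztig \cite{Lus}. Uniqueness follows from the classification in \cite{KL} and \cite{Ree}. Indeed, $2(\rho-\omega_0)$ is the neutral element of the subregular nilpotent orbit, whose centralizer in the adjoint dual group is connected.
\end{proof}

By a), $\Theta$ is invariant under diagram automorphisms.

\section{Roots and Models}\label{models}

\subsection{A Coxeter Element and its Section}

Let $w=\sigma_{\alpha_0}w_1w_2w_3$, where $w_j=\sigma_{\alpha_{j,1}}\cdots\sigma_{\alpha_{j,\ell_j-1}}$, and let $n_w$ be the corresponding product of the $n_{\alpha_v}$. The positive roots $\gamma$ with $w^{-1}\gamma<0$ are
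$$\beta_0=\alpha_0,\qquad\beta_{j,i}=\alpha_0+\alpha_{j,1}+\cdots+\alpha_{j,i}.$$
We have $\beta_v=(1-w)\omega_v$, and every root has the form $w^k\beta_v$; see \cite{Bou}, VI.1.11, Proposition 33. The root subgroups of the $\beta_v$ commute. For $c\in\mathbb{A}^r$ put
$$u(c)=\prod_vu_{\beta_v}(c_v),\qquad g(c)=u(c)n_w=\prod_vu_{\alpha_v}(\pm c_v)n_{\alpha_v}.$$
This is Steinberg's section: the map $c\mapsto\chi(g(c))$ is an isomorphism over $\ZZ$ by \cite{St}, Theorem 7.9. We use the $c_v$ as coordinates on $\fA$.

In a representation of $G$, the $v$th factor of $g(c)$ changes weights only by multiples of $\alpha_v$. Its diagonal block on the weight $\mu$ is a constant times $c_v^{(\mu,\alpha_v)}$, and is zero if $(\mu,\alpha_v)<0$. Hence $\chi_v(g(c))$ is $\pm c_v$ plus a combination of the monomials $\prod_uc_u^{(\mu,\alpha_u)}$ with $\mu<\omega_v$ dominant. None of these monomials involves $c_0$. Thus
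\begin{equation}\label{czero}
\chi_0(g(c))\mp c_0\text{ and the }\chi_v(g(c)),\ v\neq0,\text{ are independent of }c_0.
\end{equation}

Put $\theta=\alpha_0$, $\theta^+=w\theta$ and $\theta^-=w^{-1}\theta$. Applying the reflections gives
\begin{equation}\label{mesh}
\theta+\theta^+=\beta_{1,1}+\beta_{2,1}+\beta_{3,1},\qquad\theta^-=-\sum_v\alpha_v,\qquad w\beta_{j,i}=\theta^++\beta_{j,i+1}-\beta_{j,1},
\end{equation}
where $\beta_{j,\ell_j}=0$.

Let $\cH$ be the set of the $2h-4$ roots $\gamma$ with $(\gamma,\theta)=1$. It contains $\theta^\pm$ and the $\beta_{j,i}$, and it carries the involution $\gamma^*=\theta-\gamma$. A \emph{polarization} is a subset of $\cH$ containing exactly one root from each pair $\{\gamma,\gamma^*\}$. As $\theta$ is simple, the sets $\cH^+$ and $\cH^-$ of positive and negative roots in $\cH$ are polarizations. So are the sets $\Lambda^\pm=\{\gamma\in\cH:(\gamma,\theta^\pm)>0\}$. With $J=\{\nu\in\cH:(\nu,\theta^+)=1\}$ we have
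$$\Lambda^+=\{\theta^+\}\cup J,\qquad\Lambda^-=\{\theta^-\}\cup w^{-1}J.$$
From (\ref{mesh}) we see that $J$ contains $\beta_{j,1}$, the roots $\beta_{j,i}^*$ for $i\ge2$, and the roots $w\beta_{j,i}$ for $i\le\ell_j-2$. Let $J'$ be the complement in $J$ of the three roots $\beta_{j,1}$, so that $|J'|=h-6$.

Finally, write $\widehat\gamma=(1-w)^{-1}\gamma$, and let $\lambda$ be the linear form with $\lambda(\alpha_0)=0$ and $\lambda(\alpha_v)=1$ for $v\ne0$.

\begin{lem}\label{roots}
\begin{itemize}
\item[a)] For $\nu\in J'$ exactly one of the conditions $\nu<0$ and $w^{-1}\nu>0$ holds. For $\nu=\beta_{j,1}$ neither holds.
\item[b)] For every root $\gamma$ other than $\theta$ and $\theta^+$ we have $\lambda(\widehat\gamma)<\lambda(\omega_0)$.
\end{itemize}
\end{lem}
\begin{proof}
If both conditions in a) hold then $-\nu$ is one of the $\beta_v$, which is impossible since $(\nu,\theta)>0$. Neither holds exactly when $\nu$ is one of the $\beta_v$, and the only such roots in $J$ are the $\beta_{j,1}$.

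For b) we have $\widehat\gamma=w^k\omega_v$ for some $k$ and $v$. Both $\omega_0-\omega_v$ and $\omega_v-w^k\omega_v$ are nonnegative combinations of simple roots. So the inequality can fail only if both are multiples of $\alpha_0$. The first condition forces $v=0$. Comparing lengths, the second forces $\widehat\gamma$ to be $\omega_0=\widehat\theta$ or $\omega_0-\alpha_0=\widehat{\theta^+}$.
\end{proof}

\subsection{The Kazhdan-Savin Model}

The root subgroups of $\cH\cup\{\theta\}$ generate a Heisenberg group $N$. Write $[e_\gamma,e_{\gamma^*}]=\epsilon_\gamma e_\theta$. For a polarization $\Lambda$, the \emph{model} $\Lambda$ is the space of square integrable functions of $a=X_\theta\in F$ and $X_\gamma\in F$, $\gamma\in\Lambda$. On it $u_\gamma(t)$ acts by $\psi(tX_\gamma)$ for $\gamma\in\Lambda\cup\{\theta\}$, and $u_{\gamma^*}(t)$ acts by the substitution $X_\gamma\mapsto X_\gamma-\epsilon_\gamma ta$ for $\gamma\in\Lambda$. All models are identified with one another by the partial Fourier transforms
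\begin{equation}\label{FT}
\phi'(X_{\gamma^*})=|a|^{-\frac12}\int_F\phi(X_\gamma)\psi(\epsilon_\gamma X_\gamma X_{\gamma^*}/a)\,dX_\gamma.
\end{equation}

The following is the construction of \cite{KS}, in the form recalled in \cite{KP}, \S1.1, where $F$ is arbitrary. We have conjugated it by an element of the Tits group, using that $W$ is transitive on ordered pairs of roots with inner product $1$.

\begin{prop}\label{KSmodel}
The Hilbert space of $\Pi$ is, as a representation of $N(F)$, the model $\Lambda^+$. For $\alpha=\theta-\theta^+$ the elements $n_\alpha$ and $n_\alpha^{-1}$ act by the two operators
$$\phi\mapsto\psi\left(\frac{\cN(X)}{aX_{\theta^+}}\right)\phi\left(\mp X_{\theta^+},\pm a,(X_\nu)_{\nu\in J}\right).$$
Here $\cN(X)=\sum\pm X_{\nu_1}X_{\nu_2}X_{\nu_3}$, summed over all subsets $\{\nu_1,\nu_2,\nu_3\}\subset J$ with sum $\theta+\theta^+$.
\end{prop}

\begin{lem}\label{coxeter}
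As a map from the model $\Lambda^-$ to the model $\Lambda^+$, the operator $\Pi(n_w)$ is
$$\phi\mapsto\psi\left(\frac{\cN(X)}{aX_{\theta^+}}\right)\phi\left(\pm X_{\theta^+},\pm a,(\pm X_\nu)_{\nu\in J}\right),$$
where the arguments of $\phi$ are the values given to $X_\theta$, $X_{\theta^-}$ and the $X_{w^{-1}\nu}$.
\end{lem}
\begin{proof}
Write $n_w=n_\alpha^{\pm1}m$, choosing the sign so that $m$ fixes $e_\theta$. The highest root is a fundamental weight, so $m$ is a product of elements $n_\eta^{\pm1}$ with $(\eta,\theta)=0$. Any such product defines, for each $\Lambda$, a map from the model $\Lambda$ to the model $m\Lambda$ by relabelling the variables with signs. These maps commute with (\ref{FT}), so they define a single operator $R(m)$, and $R$ is multiplicative. Since $m\Lambda^-=\Lambda^+$, it suffices to show that $\Pi(n_\eta)=R(n_\eta)$.

No $\gamma\in\cH$ satisfies $\sigma_\eta\gamma=\gamma^*$, as $2\gamma$ would then be $\theta$ or $\theta\pm\eta$. So there is a polarization stable under $\sigma_\eta$. On that model the group $\mathrm{SL}_2(F)$ of the root $\eta$ has an action $\Pi_0$ by linear substitutions, which normalizes $\Pi(N(F))$ in the same way as $\Pi$ does. By the Stone-von Neumann theorem $\Pi(s)\Pi_0(s)^{-1}$ is multiplication by a function of $a$. It is therefore a homomorphism from $\mathrm{SL}_2(F)$ to an abelian group, and so is trivial. Finally $\Pi_0(n_\eta)=R(n_\eta)$.
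\end{proof}

\section{Characters and Exponential Integrals}\label{analysis}

\subsection{Stability}

We show that the exponents of $\delta$ are too large to come from a proper endoscopic group. The use of Jacquet modules to constrain endoscopic transfers is familiar from \cite{Moe}.

\begin{prop}\label{stable}
The character $\Theta$ is stable.
\end{prop}
\begin{proof}
We quote three results.

First, the space of elliptic tempered virtual characters of $G(F)$ is the orthogonal sum, for the elliptic inner product, of the transfers of the stable elliptic tempered virtual characters of the elliptic endoscopic groups $G'$. This is proved in \cite{Art}, \S\S3 and 6, and is unconditional by \cite{Wal} and \cite{Ngo}.

Second, Jacquet functors commute with transfer, and the Aubert involution preserves stability \cite{Hir}. In particular the normalized Jacquet module along $B$ of a transfer from $G'$ is zero unless $G'$ is split. In that case the real parts of its exponents are $W$-conjugate to real parts of exponents of the original virtual character.

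Third, suppose that a principal series of a split group $M$, induced from a character with real part $\mu$, has a square integrable subquotient with unitary central character. Then the roots $\gamma$ of $M$ with $(\mu,\gamma)=1$ span the same space as all the roots of $M$, and $\mu$ lies in this space; see \cite{Sil} and \cite{Hei}.

In the third statement we may take $\mu$ dominant for $M$. Each simple root $\gamma$ of $M$ then occurs in a positive root on which $\mu$ has the value $1$, so $0\le(\mu,\gamma)\le1$. Thus $\rho_M-\mu$ is dominant and $\|\mu\|\le\|\rho_M\|$.

By the list of Borel and de Siebenthal, the largest value of $\|\rho_M\|^2$ for a proper subsystem of $\Phi$ is as follows.
$$\begin{array}{c|cccc}
\Phi&D_n&E_6&E_7&E_8\\\hline
\text{subsystem}&D_{n-1}&D_5&E_6&E_7+A_1\\
\|\rho_M\|^2&\sum_{i=1}^{n-2}i^2&30&78&200\\
\|\rho-\omega_0\|^2&1+\sum_{i=1}^{n-2}i^2&42&231/2&380
\end{array}$$

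Now write $\Theta_\delta=S+S'$, with $S$ stable and $S'$ a sum of transfers from proper endoscopic groups. Every tempered representation of $G'(F)$ embeds in one induced from a discrete series of a Levi subgroup. So, by the table, no $W$-conjugate of $|\rho-\omega_0|$ occurs in the Jacquet module of $S'$. By Proposition \ref{known} c), $\delta$ is the only tempered representation which can contribute such an exponent, and it does contribute one. Hence $\delta$ has coefficient zero in $S'$. This gives $\langle S',S'\rangle=\langle\Theta_\delta,S'\rangle=0$, so $S'=0$. Thus $\Theta_\delta$ is stable, and so is $\Theta$.
\end{proof}

We regard $\Theta$ from now on as a function on $\fA(F)=F^r$. It is locally constant where $D_G\neq0$. It is locally integrable, by Harish-Chandra's theorem and because $\chi$ is submersive along the section.

\subsection{Decay along the Branch Coordinate}

\begin{lem}\label{decay}
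Let $|c_0|\to\infty$ while the other $c_v$ remain bounded. Then $g(c)$ is eventually regular semisimple and $\Theta(c)\to0$ uniformly.
\end{lem}
\begin{proof}
Choose $t\in T(\overline F)$ with $\chi(t)=\chi(g(c))$ and $|\alpha_v(t)|\ge1$ for all $v$. Every weight of the $v$th fundamental representation other than $\omega_v$ is at most $\omega_v-\alpha_v$. So $|\chi_v(t)|\le|\omega_v(t)|$, with equality if $|\alpha_v(t)|>1$. By (\ref{czero}) we have $|\omega_0(t)|\to\infty$, and hence $|\omega_v(t)|\to\infty$ for every $v$. For $v\neq0$ the value $\chi_v(t)$ is bounded, so eventually $|\alpha_v(t)|=1$. It follows that $|\alpha_0(t)|\to\infty$.

Let $L$ be the Levi subgroup with simple roots $\alpha_v$, $v\neq0$, and let $\chi_v^L$ be its irreducible character of highest weight $\omega_v$. For $v\neq0$ we have
$$\chi_v^L(t)/\omega_v(t)=\chi_v(t)/\omega_v(t)+O(|\alpha_0(t)|^{-1})\to0.$$
Thus in the factor of $L$ of type $A_{\ell_j-1}$ the suitably scaled eigenvalues of $t$ are units whose first $\ell_j-1$ elementary symmetric functions tend to zero. Their ratios tend to the nontrivial $\ell_j$th roots of unity. So $|1-\gamma(t)|$ is bounded below for every root $\gamma$ of $L$, and $g(c)$ is regular semisimple.

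We conclude that $g(c)$ is $G(F)$-conjugate to $zl$, where $l$ lies in a fixed compact subset of the regular set of $L(F)$ and $z$ tends to infinity in the split center of $L$. By Casselman's theorem \cite{Cas}, $\Theta(zl)$ is the character at $zl$ of the unnormalized Jacquet module of $\Pi$ along the unipotent radical contracted by $z$. The characters of its finitely many constituents are bounded at $l$. Their central characters tend to zero at $z$, because the matrix coefficients of $\Pi$ vanish at infinity \cite{HM}.
\end{proof}

\subsection{The Integrals $I_k$}

For $m\ge0$ put $R_j=q^{\lfloor m/\ell_j\rfloor}$, and let $\Omega_m\subset F^3$ be the lattice defined by $|x_j|\le R_j$.

\begin{lem}\label{lattice}
Let $f$ be as in \textup{(\ref{tripoly})}. Suppose that $k+m\ge1$, $|s_0|\le q^m$ and $|s_{j,i}|\le R_j^{\ell_j-i}$. Then
$$\int_C\int_{|a|=q^k}\psi(af(x))\,da\,dx=0$$
for every coset $C\neq\Omega_m$ of $\Omega_m$. In particular $I_k(f)$ may be computed with $\Omega=\Omega_m$, and it is a locally constant function of $f$.
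\end{lem}
\begin{proof}
Call the index $j$ large if $|x_j|>R_j$ on $C$. In that case $|A_j(x_j)|=|x_j|^{\ell_j}\ge q^{m+1}$, and otherwise $|A_j(x_j)|\le q^m$. Let $j',j''$ be the other two indices. Fix $x_{j'}$ and $x_{j''}$, and suppose that
\begin{equation}\label{dilate}
|x_{j'}x_{j''}|R_j>q^m,\qquad|x_{j'}x_{j''}|>\max(R_j,|x_j|)^{\ell_j-1}.
\end{equation}
By the second inequality, $f$ as a function of $x_j$ multiplies distances by $|x_{j'}x_{j''}|$. By the first, it maps the ball in which $x_j$ varies onto a ball of radius at least $q^{m+1}$. So the integral of $\psi(af)$ over $x_j$ vanishes.

If $j$ is not large then the first inequality in (\ref{dilate}) implies the second. If $j'$ and $j''$ are large then the first inequality holds, since
$$|x_{j'}x_{j''}|\,qR_j\ge q^{(m+1)(1/\ell_1+1/\ell_2+1/\ell_3)}>q^{m+1}.$$
This settles the case of exactly two large indices. If all three are large then, as $\sum1/\ell_j>1$, some $j$ has $|x_j|^{\ell_j}<|x_1x_2x_3|$, and (\ref{dilate}) holds for it.

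Suppose finally that only $j'$ is large. For fixed $x_{j'}$ and $x_{j''}$, either (\ref{dilate}) holds, or $|x_1x_2x_3|\le q^m$ for all $x_j$. In the latter case $|f(x)|\ge q^{m+1}$, and the integral over $a$ vanishes.
\end{proof}

\section{The General Case}\label{general}

For a locally integrable function on $F^r$, let $\Av_k$ denote its average over the translations of $c_0$ by $\pp^k$. We will compute $\Av_k\Theta-\Av_{k-1}\Theta$ and then sum over $k$.

\subsection{Computation of a Trace}

We introduce variables $x_\nu$ for $\nu\in J$ and $\xi_\nu$ for $\nu\in J'$, and we write $x_j=x_{\beta_{j,1}}$. For $\gamma\in\cH^+$ put
$$y_\gamma=\begin{cases}x_\gamma&\gamma\in J\\\pm1&\gamma=\theta^+\\\pm\xi_{\gamma^*}&\gamma^*\in J,\end{cases}\qquad\qquad
z_\gamma=\begin{cases}\pm x_{w(\gamma^*)}&w(\gamma^*)\in J\\\pm1&\gamma^*=\theta^-\\\pm\xi_{w\gamma}&w\gamma\in J.\end{cases}$$
These definitions make sense by Lemma \ref{roots} a). We also introduce parameters $b_v$ for $v\ne0$, and for $\gamma=\sum m_v\alpha_v$ we put $b^\gamma=\prod_{v\ne0}b_v^{m_v}$. Define
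\begin{equation}\label{phase}
\cP=c_0+\sum_{v\ne0}c_vy_{\beta_v}\pm\cN(x)+\sum_{\nu\in J'}x_\nu\xi_\nu+\sum_{\gamma\in\cH^+}\pm b^\gamma y_\gamma z_\gamma.
\end{equation}
The signs are those which arise in the next proof, and their values will not matter. All integrals are taken at $b_v=1$. The parameters $b_v$ serve only to make $\cP$ homogeneous, in the manner of the Vinberg monoid \cite{Vin}. By a \emph{box} we mean a product of balls centered at $0$, one for each variable.

\begin{prop}\label{trace}
Let $k\in\ZZ$ and $\varphi\in C_c^\infty(F^r)$. If all the radii of the box $Y$ are sufficiently large, then
$$\int\varphi\,(\Av_k\Theta-\Av_{k-1}\Theta)\,dc=q^{k(h-5)}\int\varphi(c)\int_{|a|=q^k}\int_Y\psi(a\cP)\,dx\,d\xi\,da\,dc.$$
\end{prop}
\begin{proof}
For $\gamma\in\cH\cup\{\theta\}$ let $E_\gamma(m)$ be the projection onto the vectors fixed by $u_\gamma(\pp^m)$. In a model containing the variable $X_\gamma$ it is the cutoff $|X_\gamma|\le q^m$. For large integers $m_\gamma$ put
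$$E=\left(E_\theta(k)-E_\theta(k-1)\right)\prod_{\gamma\in\cH}E_\gamma(m_\gamma).$$
The first factor is the cutoff $|a|=q^k$. On its range the other factors commute with one another, and with $\Pi(u(c))$ for $c$ in the support of $\varphi$. We evaluate
\begin{equation}\label{twoways}
\int\varphi(c)\tr\left(E\,\Pi(g(c))E\right)dc
\end{equation}
in two ways.

\emph{Evaluation in the model.} The operators $E$ and $E\,\Pi(u(c))$ act for each $a$ by a kernel in the remaining variables. These kernels are locally constant and compactly supported, jointly with $a$, because both members of each pair of dual variables are cut off. The operator of Lemma \ref{coxeter} exchanges $a$ with one of the remaining variables. Hence $E\,\Pi(g(c))E$ has a locally constant compactly supported kernel in all the variables, and has finite rank. Integrating over the diagonal, we find that its trace is
$$\int_{|a|=q^k}\int_{F^J}K_a\big((\pm a,(\pm X_\nu)),(\pm a,(X_\nu))\big)\,\psi\left(\pm\cN(X)/a^2\right)dX\,da,$$
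where $K_a$ is the kernel of $E\,\Pi(u(c))$ from the model $\Lambda^+$ to the model $\Lambda^-$.

Divide all the variables $X_\gamma$, $\gamma\in\cH$, by $a$, and write $X_\nu=ax_\nu$. A polarization has $h-2$ elements and $J$ has $h-3$, so expressing the kernel and the measure in the new variables produces a factor $|a|^{-1}$. Each transform (\ref{FT}) now has a kernel of the form $|a|^{1/2}\psi(\pm ayy')$. We compute $K_a$ by passing through the models
$$\Lambda^+\longrightarrow\cH^+\longrightarrow\cH^-\longrightarrow\Lambda^-.$$

The first arrow transforms the variables $x_\nu$ with $\nu<0$. We call the new variables $\pm\xi_\nu$, so that the phase gains the terms $x_\nu\xi_\nu$. The variables of the model $\cH^+$ are then the $y_\gamma$, and there $u(c)$ acts by $\psi(a(c_0+\sum c_vy_{\beta_v}))$.

The last arrow produces the variables indexed by the positive roots $w^{-1}\nu$, which on the diagonal take the values $\pm x_\nu$. We call the variables dual to these $\pm\xi_\nu$, and the phase again gains the terms $x_\nu\xi_\nu$. The variable of the model $\cH^-$ indexed by $\gamma^*$ is then $z_\gamma$. So the middle arrow contributes the last sum in (\ref{phase}).

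By Lemma \ref{roots} a), each $\nu\in J'$ has been used exactly once. There are thus $(h-6)+(h-2)$ transforms, and the total power of $|a|$ is $h-5$.

Given $Y$, cut off each variable in this chain by the ball of the $x_\nu$ or $\xi_\nu$ with which it is identified. Cut off the two variables indexed by $\theta^\pm$ by any large ball. Each of these cutoffs is some $E_\gamma(m)$, and every $\gamma\in\cH$ occurs. Their product on $|a|=q^k$ is therefore an operator $E$ as above, whose $m_\gamma$ are large if the radii are. For this $E$, the expression (\ref{twoways}) is the right side of the proposition.

\emph{Evaluation by the character.} For $y\in G(F)$ near $1$, the map $c\mapsto\chi(yg(c))$ is a small analytic perturbation of the identity on any given compact open set. It then preserves Haar measure and all balls of a given radius in that set. So there is a neighbourhood $V$ of $1$ such that
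\begin{equation}\label{perturb}
\int\varphi(c)\Theta(yu_\theta(t)g(c))\,dc=\int\varphi(c)\Theta(u_\theta(t)g(c))\,dc
\end{equation}
for all $y\in V$ and $t\in\pp^{k-1}$. Here $u_\theta(t)$ acts on the section by adding $t$ to $c_0$.

Let $e_K$ be the projection onto the vectors fixed by a compact open subgroup $K$. As $K$ shrinks, (\ref{twoways}) is the limit of $\int\varphi(c)\tr(e_KE\,\Pi(g(c))E)\,dc$. This is the integral of
$$\varphi(c)\,\Theta\big(y_0\,u_\theta(t_1)y_1\,g(c)\,u_\theta(t_2)y_2\big).$$
Here $y_0$ is averaged over $K$, and $y_1$ and $y_2$ are averaged over $\prod u_\gamma(\pp^{m_\gamma})$. Each $t_i$ is integrated against the difference $\mu_k$ of the invariant probability measures on $\pp^k$ and $\pp^{k-1}$.

The argument of $\Theta$ is conjugate to $yu_\theta(t_1+t_2)g(c)$, where $y=y_2u_\theta(t_2)y_0u_\theta(-t_2)y_1$. This element $y$ lies in $V$ once the $m_\gamma$ are large and $K$ is small. By (\ref{perturb}) and the identity $\mu_k*\mu_k=\mu_k$, the expression (\ref{twoways}) is the left side of the proposition.
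\end{proof}

\subsection{Reduction to Three Variables}\label{reduction}

We grade our variables by the real span of $\Phi$ modulo $\mathbb{R}\alpha_0$, setting
$$\deg x_\nu=\omega_0-\widehat\nu,\qquad\deg\xi_\nu=\widehat\nu,\qquad\deg c_v=\omega_v,\qquad\deg b_v=\alpha_v.$$
In this group $\widehat\theta=\widehat{\theta^+}=\omega_0$. In each of the three cases of their definitions we find $\deg y_\gamma=\omega_0-\widehat\gamma$ and $\deg z_\gamma=w\widehat\gamma$. It follows that $\cP$ is homogeneous of degree $\omega_0$.

By the \emph{weight} of a variable we mean the value of $\lambda$ on its degree. All weights are positive. For $x_\nu$ and $\xi_\nu$ this is Lemma \ref{roots} b), applied to $\nu$ and to $\nu^*$.

\begin{lem}\label{eliminate}
Let $Q$ be an integer polynomial in variables $u_1,v_1,\ldots,u_m,v_m$ and a family of parameters $t$, homogeneous for a system of positive weights. Suppose that the quadratic part of $Q|_{t=0}$ is $\sum u_iv_i$. Then there is $Q^\flat\in\ZZ[t]$ with the following properties.
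\begin{itemize}
\item[a)] For each value of $t$, the polynomial $Q$ has a unique critical point in $(u,v)$, and its value there is $Q^\flat(t)$.
\item[b)] Given $k$ and a compact set of values of $t$ in $F$, there are boxes $Y$, with all radii as large as we please, such that
$$\int_Y\psi(aQ)\,du\,dv=|a|^{-m}\psi(aQ^\flat(t))$$
for $|a|=q^k$ and all $t$ in the set.
\end{itemize}
If $Q$ is homogeneous for another grading of the variables, then so is $Q^\flat$.
\end{lem}
\begin{proof}
We use induction on $m$. Among the $2m$ variables let $v$ have the largest weight, so that its partner $u$ has the smallest. In a monomial divisible by $v$, the cofactor has the weight of $u$. So the cofactor either involves only parameters, or is a single one of the $2m$ variables. In the latter case it is $u$, by the hypothesis on the quadratic part. Thus
$$Q=v(u-A(t))+Q',$$
where $A(0)=0$ and $Q'$ does not involve $v$. The polynomial $Q_1=Q'|_{u=A(t)}$ satisfies the hypotheses with $m-1$ pairs, and we put $Q^\flat=Q_1^\flat$. The equations $\partial_vQ=\partial_uQ=0$ determine $u$ and $v$, and the remaining critical equations are those of $Q_1$. This gives a) and the last statement.

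For b), first choose a box for $Q_1$, and then a ball for $u$ containing all the values $A(t)$. The integral over $|v|\le R$ gives $R$ times the characteristic function of $|u-A(t)|\le(|a|R)^{-1}$. For large $R$ the integral over $u$ and $v$ is therefore $|a|^{-1}\psi(aQ_1)$, uniformly in the other variables.
\end{proof}

We apply the lemma to $\cP$, with the pairs $(x_\nu,\xi_\nu)$ for $\nu\in J'$. The result is a polynomial $\cP^\flat\in\ZZ[b,c,x_1,x_2,x_3]$ of degree $\omega_0$.

\begin{prop}\label{normal}
After a change of sign of $x_1$ and finitely many substitutions $x_j\mapsto x_j-M$, the polynomial $\cP^\flat|_{b=1}$ becomes an element $\kappa(c)$ of some $\cB_\varepsilon$. Here each $M$ is a monomial in $c$ and $x$ whose weight in $x$ is less than that of $x_j$. The map $\kappa:\fA\to\cB_\varepsilon$ is an isomorphism over $\ZZ$, and $\kappa(c)-c_0$ is independent of $c_0$.
\end{prop}
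\begin{proof}
\emph{Removal of mixed terms.} At $b=c=0$ the critical point has $x_\nu=0$ for $\nu\in J'$, so that $\cP^\flat=\pm x_1x_2x_3$ by (\ref{mesh}). We make this sign $+$ by changing that of $x_1$ if necessary. Every other monomial of $\cP^\flat$ has positive weight in $(b,c)$.

Among these other monomials consider the mixed ones, that is, those involving at least two of the $x_j$. Choose one of least weight in $(b,c)$, say $Mx_1x_2$. Then $M$ has the degree of $x_3$ and does not involve $x_3$. The substitution $x_3\mapsto x_3-M$ removes this monomial, and otherwise changes only monomials of greater weight in $(b,c)$. There are finitely many monomials of degree $\omega_0$, so the process ends with a homogeneous polynomial
$$f=x_1x_2x_3+s_0+\sum_{j}\sum_{i\ge1}s_{j,i}x_j^i,\qquad s_0,s_{j,i}\in\ZZ[b,c].$$
By weight, $c_0$ occurs in $f$ only as the term $c_0$.

\emph{Restriction to one arm.} Fix $j$ and set $b_v=c_v=0$ for the nodes $v$ of the other two arms. Abbreviate $\ell=\ell_j$, $\beta_i=\beta_{j,i}$, $c_i=c_{j,i}$ and $y_i=y_{\beta_i}$. In the last sum of (\ref{phase}) only the roots $\gamma=\beta_i$ survive. We have $y_1=x_j$, and $y_i=\pm\xi_{\beta_i^*}$ for $i\ge2$. By (\ref{mesh}) we have $z_{\beta_i}=\pm\xi_{w\beta_i}$ for $i\le\ell-2$, and $z_{\beta_{\ell-1}}=\pm x_j$.

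Every other $\xi_\nu$ occurs only in $x_\nu\xi_\nu$, so the corresponding $x_\nu$ vanishes at the critical point. The roots of $J$ which remain are the three $\beta_{j',1}$, together with $\beta_{i+1}^*$ and $w\beta_i$ for $1\le i\le\ell-2$. Compare the coefficients of $\alpha_0$ and of the two $\alpha_{j',1}$ with $j'\neq j$. We find that the triples of these roots with sum $\theta+\theta^+$ are $\{\beta_{1,1},\beta_{2,1},\beta_{3,1}\}$ and the $\{\beta_1,w\beta_i,\beta_{i+1}^*\}$. So we need the critical value of
\begin{multline*}
c_0+x_1x_2x_3+\sum_{i=1}^{\ell-1}\pm c_iy_i\pm b^{\beta_{\ell-1}}y_{\ell-1}x_j\\
+\sum_{i=1}^{\ell-2}\left(x_{\beta_{i+1}^*}(\pm y_{i+1}\pm x_jx_{w\beta_i})+\xi_{w\beta_i}(x_{w\beta_i}\pm b^{\beta_i}y_i)\right).
\end{multline*}
Both inner brackets vanish at the critical point, which gives $y_{i+1}=\pm b^{\beta_i}x_jy_i$. With $c_\ell=1$, the critical value is
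\begin{equation}\label{arm}
c_0+x_1x_2x_3+\sum_{i=1}^{\ell}\pm b^{\beta_1+\cdots+\beta_{i-1}}c_ix_j^i.
\end{equation}
This has no mixed term to be removed. So all the monomials $M$ above vanish under our specialization, and (\ref{arm}) is also the specialization of $f$.

\emph{The coefficients.} Let $\lambda_m$ be the coefficient of the last simple root of the $m$th arm. This linear form is nonnegative on the degrees of the $b_v$ and positive on those of the $c_v$. By (\ref{cartan}), the sequence $i\mapsto\lambda_m(\omega_{j,i})$ is linear for $m\ne j$, and is concave but not linear for $m=j$. So for $0<i<\ell_j$ we have
\begin{equation}\label{concave}
\lambda_m(\omega_{j,i})\ge(1-i/\ell_j)\lambda_m(\omega_0),\quad\text{with equality exactly when }m\neq j.
\end{equation}

The degree of $s_{j,i}$ is $\omega_0-i(\omega_0-\omega_{j,1})$. For $m\ne j$ the value of $\lambda_m$ on it is $(1-i/\ell_j)\lambda_m(\omega_0)$. Hence $s_{j,i}=0$ for $i>\ell_j$, and $s_{j,\ell_j}$ does not involve $c$. The degrees of the $b_v$ are linearly independent, so a homogeneous polynomial in $b$ is a multiple of one monomial. By (\ref{arm}) we conclude that $s_{j,\ell_j}=\pm1$ at $b=1$. Thus $\kappa(c)=f|_{b=1}$ lies in some $\cB_\varepsilon$.

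The remaining coefficients $s_v$ are indexed by the nodes. Put $L(v)=(\lambda_m(\omega_v))_m\in\mathbb{R}^3$. By (\ref{concave}) the map $L$ is injective. The monomial of $s_v$ displayed in (\ref{arm}) does not involve $b_u$ for an end node $u$, so the values of the $\lambda_m$ on $\deg s_v$ are given by $L(v)$. Therefore $s_v$ is the sum of $c_v$ times a polynomial in $b$, and a polynomial in $b$ and the $c_u$ with $u\neq v$ and $L(u)\le L(v)$ in each coordinate. The coefficient of $c_v$ is homogeneous, so by (\ref{arm}) it is $\pm1$ at $b=1$. Hence $\kappa$ is triangular with diagonal entries $\pm1$.
\end{proof}

\subsection{The Character Formula}

\begin{prop}\label{formula}
For every $k$ we have
\begin{equation}\label{shell}
\Av_k\Theta-\Av_{k-1}\Theta=q^kI_k\circ\kappa
\end{equation}
almost everywhere. If $D_G(c)\ne0$ then $I_k\circ\kappa$ vanishes on a fixed neighbourhood of $c$ for all large $k$, and $\Theta(c)=\sum_kq^kI_k(\kappa(c))$.
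\end{prop}
\begin{proof}
Fix $k$ and $\varphi$. Let $d_j$ be the weight of $x_j$, and let $\Omega$ be the box $|x_j|\le R^{d_j}$. For large $R$ and $c$ in the support of $\varphi$, the substitutions of Proposition \ref{normal} preserve $\Omega$ and its measure. In Proposition \ref{trace} take $Y$ to be the product of $\Omega$ with a box furnished by Lemma \ref{eliminate} b). Removing the $h-6$ pairs changes the factor $q^{k(h-5)}$ to $q^k$. This proves (\ref{shell}) after integration against $\varphi$, and hence almost everywhere.

Let $V$ be a ball about $c$ of radius $q^{-k_0}$ on which $\Theta$ is constant. Since $I_k$ is locally constant, (\ref{shell}) shows that $I_k\circ\kappa$ vanishes on $V$ for $k>k_0$. It also shows that
\begin{equation}\label{partial}
\Theta-\sum_{k>-m}q^kI_k\circ\kappa=\Av_{-m}\Theta
\end{equation}
almost everywhere on $V$. In particular each $\Av_{-m}\Theta$ is essentially bounded on $V$.

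Given $\eta>0$, Lemma \ref{decay} provides $m_0$ such that $|\Theta|\le\eta$ on all translates of $V$ in the coordinate $c_0$ by elements outside $\pp^{-m_0}$. For $m\ge m_0$ we then have
$$|\Av_{-m}\Theta|\le q^{m_0-m}|\Av_{-m_0}\Theta|+\eta$$
almost everywhere on $V$. So the left side of (\ref{partial}), which is locally constant, tends to zero uniformly on $V$.
\end{proof}

\subsection{Admissible Parametrizations}

It remains to show that $\kappa$ is admissible and that the choice of admissible parametrization does not matter.

\begin{lem}\label{discriminant}
The set $\Delta$ of $f\in\cB_\varepsilon$ for which the surface $f=0$ is singular is an irreducible closed hypersurface. The $f\in\cB_\varepsilon(F)$ with an $F$-rational singular point are Zariski dense in it.
\end{lem}
\begin{proof}
The equations $f(x)=df(x)=0$ determine $s_0$ and the $s_{j,1}$ in terms of $x$ and the other coefficients. So the pairs $(f,x)$ satisfying them form an affine space of dimension $r-1$. It suffices to show that its projection to $\cB_\varepsilon$ is finite.

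Consider a solution in a valued field, trivially valued on $F$, for which the coefficients of $f$ are integral. We have $x_jA_j'(x_j)=-x_1x_2x_3$ for each $j$. If some $x_j$ is not integral, it follows that $|x_j|^{\ell_j}=|x_1x_2x_3|>1$ for all three $j$. This contradicts $\sum1/\ell_j\neq1$. The projection is thus proper and affine, and so is finite.
\end{proof}

\begin{prop}\label{admissible}
The parametrization $\kappa$ is admissible.
\end{prop}
\begin{proof}
Suppose that $f=\kappa(c)$ has a singular point $x^0\in F^3$ and that $D_G(c)\ne0$. Let $e$ run over the polynomials $e_0+\sum_{j}\sum_{0<i<\ell_j}e_{j,i}x_j^i$ with coefficients in $\pp^{k_0}$. By Proposition \ref{formula} we may choose $k_0$ so that $I_k(f+e)=0$ for all such $e$ and all $k>k_0$.

Take $t\in F$ with $|t|=q^k$, and integrate $I_k(f+e)\psi(-te(x^0))$ over $e$. We find that $\psi(af(x))$ has integral zero over the nonempty open set given by
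$$|a-t|\le q^{k_0},\qquad|ax_j^i-t(x_j^0)^i|\le q^{k_0}\quad(0<i<\ell_j).$$
On this set $|x-x^0|=O(|t|^{-1})$. Since $f$ vanishes to order two at $x^0$, we get $|af(x)|=O(|t|^{-1})$. For large $k$ the integrand is therefore $1$, which is a contradiction.

By Lemma \ref{discriminant} it follows that $\kappa^{-1}(\Delta)$ is contained in the locus $D_G=0$. Both are irreducible hypersurfaces, so they are equal.
\end{proof}

\begin{prop}\label{unique}
Let $g\mapsto f_g$ and $g\mapsto f_g'$ be admissible parametrizations. Then there are a diagram automorphism $\tau$ and roots of unity $t,t_1,t_2,t_3\in F$ such that
$$f'_{\tau(g)}(x_1,x_2,x_3)=tf_g(t_1x_1,t_2x_2,t_3x_3).$$
\end{prop}
\begin{proof}
We first show that an automorphism of $\fA$ over $\overline F$ which preserves the locus $D_G=0$ is the product of a diagram automorphism and a translation by $Z$. We may work over $\mathbb{C}$. The affine Weyl group is the quotient of the fundamental group of $\{D_G\ne0\}$ by the squares of the meridians. So our automorphism induces an automorphism of the affine Weyl group. This preserves the lattice of translations, which is the set of elements with finitely many conjugates. The automorphism therefore lifts to the regular set of $T$, and by normalization to $T$.

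The lift is a group automorphism followed by a translation, and it permutes the divisors $\ker\gamma$ for $\gamma\in\Phi$. Their intersection is $Z$, so the translation lies in $Z$. The group automorphism then permutes the roots. This proves the claim.

A rescaling $f\mapsto tf(t_1x_1,t_2x_2,t_3x_3)$ maps $\cB_\varepsilon$ to $\cB_{\varepsilon'}$ exactly when $tt_1t_2t_3=1$ and $tt_j^{\ell_j}=\varepsilon_j'/\varepsilon_j$. These equations have $\ell_1\ell_2\ell_3(\sum1/\ell_j-1)=|Z|$ solutions in $\overline F$, all in roots of unity. For $\varepsilon'=\varepsilon$ they form a group $S$. Through $g\mapsto f_g$ this group acts faithfully on $\fA$, and by the claim it permutes the $|Z|$ points of $\chi(Z)$.

We check that the action on $\chi(Z)$ is simply transitive. A nontrivial element of $S$ fixing $\chi(1)$ would be a diagram automorphism of order dividing $|Z|$. The type would then be $D_n$, and the element would exchange two fundamental characters and so fix a hypersurface. But a nontrivial element of $S$ rescales at least two coefficients of $f$ nontrivially. Indeed, if $t=1$ then two of the $t_j$ differ from $1$, and if $t\ne1$ then $tt_1\neq1$ because $(tt_1)^2=t$.

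Consequently there is exactly one rescaling $\cB_\varepsilon\to\cB_{\varepsilon'}$ which carries $f_1$ to $f_1'$. Being unique, it is defined over $F$. The automorphism of $\fA$ which it induces fixes $\chi(1)$, and so is a diagram automorphism.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{MAIN})]
Propositions \ref{stable}, \ref{formula} and \ref{admissible} prove the theorem for $\kappa$. The integrals $I_k$ are unchanged by rescaling by units, and $\Theta$ is invariant under diagram automorphisms. The general case therefore follows from Proposition \ref{unique}.
\end{proof}

We can now justify the example (\ref{Dn}). Put $Q(z)=\prod(t_i+t_i^{-1}-z)$. The coefficients of $C$ are related to the traces on the first $n-2$ exterior powers by an invertible triangular substitution, so (\ref{Dn}) is an isomorphism. Since $Q(\pm2)=(\chi_+\mp\chi_-)^2$, the remainder in the division is $\chi_+^2+\chi_-^2-\chi_+\chi_-z$. For $x_3\neq\pm2$, completing the square in $x_1$ and $x_2$ therefore leaves the constant term $Q(x_3)/(x_3^2-4)$. So the surface is singular when $Q$ has a double root other than $\pm2$, as it does at a general point of $D_G=0$. Lemma \ref{discriminant} then gives admissibility.

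\section{The Compact Case}\label{compact}

To prove Theorem \ref{MAINCOMPACT} we need the mean value of $\Theta$ on the integral points of $\fA$.

\begin{lem}\label{mean}
We have $\int_{\OO^r}\Theta(c)\,dc=1-q^{-1}$.
\end{lem}
\begin{proof}
Work first over the residue field. Let $U_w$ be the product of the root subgroups of the $\beta_v$, and let $\dot w$ be any representative of $w$. Then $U_w\dot w$ is a section of $\chi$, and conjugation gives a bijection $U\times U_w\dot w\to U\dot wU$; see \cite{St}, 1.4 and 8.9, and \cite{HL}. Hence $\chi$ is smooth at the points of $BwB$, and all its rational fibers contain the same number of rational points of $BwB$.

Let $\mathcal{I}$ be the Iwahori subgroup attached to $B$, with volume $1$. It follows that $\chi$ carries Haar measure on $\mathcal{I}n_w\mathcal{I}$ to $q^r$ times Haar measure on $\OO^r$. So the integral is $q^{-r}$ times the trace of $T_w=\prod_vT_v$ on the module of Proposition \ref{known} b).

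Write $T_v=q-P_v$ and expand the product. The operator $P_v$ has rank one and trace $q+1$. For $u\neq v$ the product $P_uP_v$ has trace $q$ if the nodes are adjacent, and is zero otherwise. The Dynkin diagram is a tree, so a product of three or more distinct $P_v$ has trace zero. Therefore
\[\tr T_w=(r+1)q^r-r(q+1)q^{r-1}+(r-1)q^{r-1}=q^r-q^{r-1}.\qedhere\]
\end{proof}

\begin{proof}[Proof (of Theorem \ref{MAINCOMPACT})]
By Proposition \ref{unique} we may use the parametrization $\kappa$, which identifies $\OO^r$ with $\cB_\varepsilon(\OO)$. If $g$ is compact then $\chi(g)\in\OO^r$, so $f_g$ has integral coefficients.

Let $f\in\cB_\varepsilon(\OO)$. For $k\ge1$ we apply Lemma \ref{lattice} with $m=0$. The integral of $\psi(af(x))$ over $|a|=q^k$ is $q^k\mathbf{1}_{\pp^k}(f(x))-q^{k-1}\mathbf{1}_{\pp^{k-1}}(f(x))$. Integrating over $\OO^3$ gives
$$q^kI_k(f)=q^{-k}\left(N_k-q^2N_{k-1}\right).$$

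For $k\le0$ we apply Lemma \ref{lattice} with $m=1-k$. On $\Omega_m$ we have $|x_j|^i\le q^{m-1}$ for $0\le i<\ell_j$. So for $|a|=q^k$ the coefficients $s_v$ have no effect on $\psi(af(x))$. Thus $\sum_{k\le0}q^kI_k(f)$ is a constant independent of $f\in\cB_\varepsilon(\OO)$. By Proposition \ref{formula} and (\ref{partial}) it equals $\Av_0\Theta$ almost everywhere on $\OO^r$. By Lemma \ref{mean} the constant is $1-q^{-1}$, and the result follows from Theorem \ref{MAIN}.
\end{proof}

For example, if the reduction of the surface $f_g=0$ is smooth, then Hensel's lemma leaves only the term $k=1$, and $\Theta(g)=1-q+(N_1-1)/q$.

\end{document}
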